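\documentclass[11pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}

\DeclareMathOperator*{\EE}{E}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\need}{need}
\newcommand{\Pd}{\mathsf{P}}
\newcommand{\Inv}{\mathsf{Inv}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\title{Black-Box Amplification of One-Way Functions\\
Needs Superlinear Input Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

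\begin{document}
\maketitle

\begin{abstract}
We study the input length of fully black-box constructions of a strong
one-way function from an arbitrary weak one-way function on $n$ bits.

We prove that lowering the inversion probability from $1-\delta$ to
$\epsilon$ with polynomially many calls requires inputs of length
$\Omega\big(\min(\frac n\delta\log\frac1\epsilon,\,n^{3/2}/\sqrt{\log n})\big)$.
The calls may be adaptive and the post-processing is arbitrary.
Hence there is no security-preserving (linear-length) amplification in
this model, which answers a question going back to Goldreich,
Impagliazzo, Levin, Venkatesan and Zuckerman (FOCS, 1990). Whenever the
first term is the smaller one, Yao's direct product is optimal up to a
constant factor.

The main tool is an upper tail bound for polynomials of high degree,
obtained from the growth boundedness argument of Hązła and Holenstein
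(STACS, 2015).
\end{abstract}

\section{Introduction}

\paragraph*{Motivation and previous work}
A function $f$ on $n$ bits is weakly one-way if efficient algorithms fail
to invert it on a $\delta$ fraction of the inputs. Yao \cite{Yao82} showed
that $(f(x_1),\ldots,f(x_t))$ with $t=O(\frac1\delta\log\frac1\epsilon)$
cannot then be inverted with probability $\epsilon$. The input grows from
$n$ to $tn$ bits, so the security, measured against the input length,
deteriorates. An amplification is called \emph{security preserving} if its
input has $O(n)$ bits.

Goldreich, Impagliazzo, Levin, Venkatesan and Zuckerman \cite{GILVZ90} used
expander walks to obtain security-preserving amplification for permutations,
and also treated regular functions. Haitner, Harnik and Reingold
\cite{HHR06} achieved length $O(n\log n)$ for regular functions of unknown
regularity. Whether arbitrary one-way functions can be amplified with short
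inputs is a long-standing question, see \cite[Chapter 2]{Gol01} and
\cite{BCKR21}.

Two lower bounds are closest to our work. Lin, Trevisan and Wee
\cite{LTW05} proved that a fully black-box construction makes
$q=\Omega(\frac1\delta\log\frac1\epsilon)$ calls and has input length at
least $n+\Omega(\log\frac1\epsilon)-O(\log q)$. This holds even for
permutations, and it leaves room for linear length. Brzuska, Couteau,
Karanko and Rohrbach \cite{BCKR21} proved a bound of $\Omega(1/\delta)$ on
the input length of direct product constructions, whose calls are
non-adaptive and whose post-processing is restricted. We know of no earlier
superlinear bound for general constructions.

Our method comes from concentration inequalities. Building on
\cite{IK10,JOR04}, Hązła and Holenstein \cite{HH15} bound the upper tail of
a polynomial with positive coefficients by sampling its monomials one after
another. If conditioning on the earlier samples cannot increase the
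expectation by much, then the polynomial is \emph{growth bounded} and its
tail is thin. Holenstein and Sinha \cite{HS12} applied this to
constructions of pseudorandom generators. There the degree is the number of
calls, and the bound loses a factor exponential in the degree, so it applies
to $O(n/\log n)$ calls. To bound the input length we have to allow any
polynomial number of calls.

\paragraph*{Our contributions}
We use the standard notion of a fully black-box construction
\cite{RTV04,LTW05}. Only queries are counted, and running time is
unrestricted.

\begin{definition}\label{def:amp}
A \emph{$(\delta,\epsilon)$-amplifier} with parameters $(n,m,q,Q)$ consists
of two oracle algorithms. The construction $g$ is deterministic, takes
$w\in\{0,1\}^m$, makes at most $q$ queries to
$f:\{0,1\}^n\to\{0,1\}^n$ and outputs a string. The reduction $R$ is
randomized and makes at most $Q$ queries. For every $f$ and every function
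$A$,
\begin{align*}
\Pr_w\big[g^f(A(g^f(w)))=g^f(w)\big]\ge\epsilon
\quad\Longrightarrow\quad
\Pr_{x,R}\big[f(R^{f,A}(f(x)))=f(x)\big]\ge1-\delta\;.
\end{align*}
\end{definition}

\begin{theorem}\label{thm:main}
There is $c>0$ such that the following holds for all large $n$. If
$0<\delta\le\frac12$, $0<\epsilon\le c$ and $1\le q,Q\le2^{cn}$, then every
$(\delta,\epsilon)$-amplifier with parameters $(n,m,q,Q)$ satisfies
\begin{align*}
m\ge c\cdot\min\Big(\frac n\delta\log\frac1\epsilon\,,\;
\frac{n^{3/2}}{\sqrt{\log(qn)}}\Big)\;.
\end{align*}
\end{theorem}

A construction of a strong one-way function has polynomial $q$, and it has
a polynomial-time reduction for every inverse polynomial $\epsilon$.
Therefore:

\begin{corollary}
A fully black-box construction of a strong one-way function from a weak one
has input length $\omega(n\log n)$, already for $\delta=\frac12$. For
$\delta\le n^{-1/2}$ it has input length $\Omega(n^{3/2}/\sqrt{\log n})$.
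\end{corollary}

The proof has two ingredients. The first is an upper tail bound for
polynomials that count accepting computations (Theorem~\ref{thm:tail}). It
tolerates very high degree, at the price of discarding some monomials,
which can be recognised with few queries. The second is a choice of an
irregular function $f$ for which a typical computation of $g$ has only
$O(1+m/n)$ queries where a challenge could be embedded
(Theorem~\ref{thm:few}). We combine them in Section~\ref{sec:amp}, and
discuss tightness and limitations in Section~\ref{sec:opt}.

\paragraph*{Notation}
Logarithms and entropies are binary, $Y:=\{0,1\}^n$, and $n$ is always
large enough. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We
write $a\leftarrow A$ for a uniform choice. Inputs of $f$ are called
\emph{positions}. If an object $Z$ records some positions together with
values, then $\dom Z$ is the set of these positions, and $Z\subseteq f$
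means that $f$ takes these values. The function $f[D\to y]$ equals $y$ on
$D$ and agrees with $f$ elsewhere. We write $f[x\to y]$ if $D=\{x\}$.

\section{A Simple Growth Argument}\label{sec:simple}

We first restate the argument of \cite{HH15} in terms of entropy, since
this is the form that we will extend.

Let $L$ be a finite set of positions. A \emph{system of depth $q$} is a
finite indexed family of decision trees that query $f\in Y^L$. Each path
has at most $q$ queries, all distinct, and some leaves are accepting. A
\emph{run} $T$ is the index of a tree together with a path from its root to
a leaf. Its $i$-th position is $x_i(T)$, with $x_i(T):=\bot$ if the path is
shorter. Let
\begin{align*}
p(f):=\big|\{T: T\text{ is an accepting run and }T\subseteq f\}\big|\;.
\end{align*}
This is a polynomial of degree at most $q$, with positive coefficients, in
the indicators of the events $f(x)=y$. It never exceeds the number of
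trees.

Let $f$ have any distribution, and let $Z\subseteq f$ be a random variable,
which may also carry other information. The \emph{deficiency} of $f$ given
$Z$ is
\begin{align*}
\df(Z):=n\EE\big[|L\setminus\dom Z|\big]-H(f\mid Z)\ge0\;.
\end{align*}
The chain rule gives three facts.
\begin{enumerate}
\item[(D1)] Appending to $Z$ a variable $\sigma$, without changing
$\dom Z$, increases $\df(Z)$ by $I(f;\sigma\mid Z)\le H(\sigma\mid Z)$.
\item[(D2)] If $Z$ determines the position $x$, then appending $f(x)$
decreases $\df(Z)$ by
$\EE_z\big[\one[x\notin\dom z]\,(n-H(f(x)\mid Z=z))\big]\ge0$.
\item[(D3)] Appending a run $T\subseteq f$ decreases $\df(Z)$ by
$n\EE[|\dom T\setminus\dom Z|]-I(f;T\mid Z)$, which may be negative.
\end{enumerate}
Next, suppose that $T$ is distributed on a set $\mathcal T$ of runs, each of
which is consistent with a fixed partial function $C$. Jensen's inequality
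gives
\begin{align}\label{eq:gibbs}
H(T)-n\EE\big[|\dom T\setminus\dom C|\big]
\le\log\sum_{T'\in\mathcal T}2^{-n|\dom T'\setminus\dom C|}\;.
\end{align}
The sum is the expected number of runs from $\mathcal T$ that are contained
in a uniformly random extension of $C$.

\begin{lemma}\label{lem:toy}
Let $t>0$ and let $u\ge1$ be an integer. If
$\Pr_{f\leftarrow Y^L}[p(f)\ge t]\ge2^{-M}$, then some union $C$ of fewer
than $u$ runs satisfies
$\mu(C):=\EE_{f\leftarrow Y^L}[p(f)\mid C\subseteq f]\ge t\,2^{-M/u}$.
\end{lemma}

\begin{proof}
Choose $f$ uniformly subject to $p(f)\ge t$, and then choose accepting runs
$T_1,\ldots,T_u\subseteq f$ uniformly and independently. The deficiency is
at most $M$ initially and stays nonnegative, so some $T_r$ decreases it by
at most $M/u$. By (D3) and \eqref{eq:gibbs}, this decrease is at least
$\log t-\EE[\log\mu(T_1\cup\dots\cup T_{r-1})]$.
\end{proof}

Thus a heavy upper tail is explained by a few planted runs. This is the
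growth boundedness bound of \cite{HH15}, read in the contrapositive. We
will need an explanation that can be \emph{found} with few queries to $f$,
starting from a single run.

\section{Local Growth Boundedness}\label{sec:local}

A \emph{test} is a deterministic algorithm that receives a run, queries
$f$, and decides whether to \emph{flag} the run. The next theorem says that
the unflagged runs obey a strong tail bound, and that runs are rarely
flagged when $p(f)$ is small. It makes no assumption on the expectation of
$p$ or of its derivatives.

\begin{theorem}\label{thm:tail}
There is $c_0>0$ with the following property. Let $M\ge n$ and
\begin{align}\label{eq:range}
(M/n)^2\log(qn)\le c_0n\;.
\end{align}
For every system of depth $q$ with at most $2^M$ trees there is a collection
of tests such that, for $f\leftarrow Y^L$:
\begin{enumerate}
\item On any run and any oracle, the tests make at most $2^{n/10}$ queries
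in total.
\item With probability at least $1-2^{-M}$ there is a set $B(f)\subseteq L$
of size at most $2^{n/10}$ such that all but at most $2^{4n/5}$ accepting
runs $T\subseteq f$ are flagged by a test whose queries lie in $B(f)$.
\item If $p_{\mathrm{flag}}(f)$ counts the accepting runs $T\subseteq f$
flagged by some test, then
\begin{align*}
\EE\big[p_{\mathrm{flag}}(f)\cdot\one[p(f)\le2^{n/2}]\big]
\le2^{-n/10}\EE[p(f)]\;.
\end{align*}
\end{enumerate}
\end{theorem}

Set $u:=\lceil200M/n\rceil$, $\tau:=\log(2uq)$ and
$k:=\lfloor n/(100\tau)\rfloor$. For small $c_0$, condition
\eqref{eq:range} implies
\begin{align}\label{eq:params}
M\le n^{3/2},\qquad uq\le2^{c_0n},\qquad
u\tau\le\frac{uM\tau}{n}\le402c_0n,\qquad k\ge\frac n{200\tau}\;.
\end{align}

Our tests work in at most $u$ \emph{rounds} of $q$ \emph{steps} each, and
keep a record $V$ called the \emph{view}. A \emph{learner} is a rule that
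assigns to each view $V$ a set $O(V)$ of at most $2^{n/100}$ positions.
Suppose that step $i$ of some round begins with view $V$. First a
\emph{message} $\sigma\in\{x_i(T),\bot\}$ is appended to the view, where $T$
is the given run. A message other than $\bot$ is an \emph{announcement}.
Then $f$ is queried, in a fixed order, on $O(V)$ and on the announced
position (if there is one), and the results are appended.

A view is \emph{short} if it consists of complete rounds (possibly none) and
contains at most $k$ announcements. A run $T'$ \emph{fits} $V$ if, for all
$i$, each announcement made in step $i$ of a round equals $x_i(T')$. Let
\begin{align*}
\mu(V):=\EE_{f\leftarrow Y^L}\Big[\,\big|\{T'\subseteq f:
T'\text{ is accepting and fits }V\}\big|\;\Big|\;V\subseteq f\Big]\le2^M\;.
\end{align*}
These numbers play the role of the expected partial derivatives in
\cite{KV00,HH15}. The local version of Lemma~\ref{lem:toy} is as follows
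(see Section~\ref{sec:learner} for the proof).

\begin{lemma}\label{lem:learner}
Let $\cB\subseteq Y^L$ have density at least $2^{-M}$. For each $f\in\cB$
let $\cA(f)$ be a nonempty set of accepting runs contained in $f$. Then
there is a learner such that, for at least a $1/n$ fraction of $f\in\cB$,
it has a short view $V\subseteq f$ with
\begin{align*}
\big|\{T\in\cA(f):T\text{ fits }V\}\big|\ge2^{-n/25}|\cA(f)|
\qquad\text{and}\qquad\mu(V)\ge2^{-n/10}|\cA(f)|\;.
\end{align*}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Initially, let $\cA(f)$ consist of all accepting runs in $f$ and let
$B(f):=\emptyset$. Put $\cB:=\{f:|\cA(f)|>2^{4n/5}\}$. As long as $\cB$ has
density at least $2^{-M}$, apply Lemma~\ref{lem:learner} and keep the
learner. For each $f$ that has a view $V$ as in the lemma, delete from
$\cA(f)$ the runs fitting $V$, and add $\dom V$ to $B(f)$. Then update
$\cB$.

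The quantity $\Psi:=\EE_f[\one[f\in\cB]\ln|\cA(f)|]$ satisfies
$\Pr[\cB]\le\Psi\le M\Pr[\cB]$. One iteration decreases it by at least
$2^{-n/25}\Pr[\cB]/n\ge2^{-n/25}\Psi/(nM)$. Hence we stop after
$O(nM^22^{n/25})\le2^{n/20}$ iterations.

We define one test for every learner kept, every $0\le r\le u$, and every
set $J$ of at most $k$ steps in the first $r$ rounds. The test executes $r$
rounds and makes announcements exactly in the steps of $J$. It flags $T$ if
the resulting view has $\mu(V)\ge2^{7n/10}$. (If $T$ is too short to supply
an announcement, it is not flagged.) There are at most
$2^{n/20}(u+1)(2uq)^k\le2^{0.07n}$ tests, and each makes at most
$uq(2^{n/100}+1)\le2^{n/50}$ queries. This gives (1).

Suppose a run was deleted from $\cA(f)$ because it fits $V$. Then
$\mu(V)\ge2^{7n/10}$, and on this run one of the tests produces exactly the
view $V$. Since $|B(f)|\le2^{n/20+n/50}$, part (2) holds for all $f$ outside
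the final set $\cB$.

For (3), fix a test and let $V$ range over the views it can produce. It
produces $V$ from $(T,f)$ if and only if $V\subseteq f$ and $T$ fits $V$.
So $\sum_V\Pr[V\subseteq f]\,\mu(V)\le\EE[p(f)]$, and the test contributes
at most
\begin{align*}
\sum_{V:\,\mu(V)\ge2^{7n/10}}\Pr[V\subseteq f]\cdot2^{n/2}
\le2^{-n/5}\EE[p(f)]
\end{align*}
to the left-hand side of (3). Summing over the tests finishes the proof.
\end{proof}

\subsection{An entropy inequality}

Let $b$ be a random variable in $Y$. For an event $E$ put
$\Delta(E):=\Pr[E]\,(n-H(b\mid E))$, with $\Delta(E):=0$ if $\Pr[E]=0$.

\begin{lemma}\label{lem:cover}
If $\Pr[E_1\cup E_2]=1$ and $E_3:=E_1\cap E_2$, then
\begin{align*}
n-H(b)\le9\big(\Delta(E_1)+\Delta(E_2)+\Delta(E_3)\big)\;.
\end{align*}
\end{lemma}

\begin{proof}
Let $\phi(\xi):=(1+\xi)\ln(1+\xi)-\xi$ for $\xi\ge-1$, and let
$\psi(\xi):=\phi(|\xi|)$ for all real $\xi$. The function $\psi$ is even and
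convex, and $\psi(0)=0$. From $\ln(1+3\xi)\le3\ln(1+\xi)$ for $\xi\ge0$ we
get $\psi(3\xi)\le9\psi(\xi)$. On $[-1,0]$ the Taylor series give
$\xi^2/3\le\psi(\xi)\le\xi^2/2\le\phi(\xi)\le\xi^2$. Hence
$\psi\le\phi\le3\psi$ on $[-1,\infty)$.

Fix $y\in Y$, and put $\xi:=2^n\Pr[b=y]-1$ and
$\xi_j:=2^n\Pr[b=y\mid E_j]-1$, omitting events of probability zero. By
inclusion--exclusion,
$\xi=\Pr[E_1]\xi_1+\Pr[E_2]\xi_2-\Pr[E_3]\xi_3$. The weights $\Pr[E_j]/3$
sum to at most one, so
\begin{align*}
\phi(\xi)\le3\psi(\xi)\le\sum_{j=1}^3\Pr[E_j]\,\psi(3\xi_j)
\le9\sum_{j=1}^3\Pr[E_j]\,\phi(\xi_j)\;.
\end{align*}
Now average over $y\leftarrow Y$. The average of $\phi(\xi)$ is
$(n-H(b))\ln2$, and that of $\phi(\xi_j)$ is $(n-H(b\mid E_j))\ln2$.
\end{proof}

\subsection{Constructing the learner}\label{sec:learner}

In this section we prove Lemma~\ref{lem:learner}. As in
Lemma~\ref{lem:toy}, we sample runs until one of them barely decreases the
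deficiency. Between two samples we spend a round on learning where a
typical run meets the samples.

\paragraph*{The experiment}
Choose $f\leftarrow\cB$ and $T\leftarrow\cA(f)$. We maintain a view $V$ and
a list $S$ of sampled runs, both initially empty. Round $r=1,\ldots,u$
proceeds as follows.
\begin{itemize}
\item If $V$ is short, draw $T_r$ from the conditional distribution of $T$
given $(f,V,S)$, conditionally independently of $T$. Otherwise let $T_r$ be
empty. Append $T_r$ to $S$.
\item For $i=1,\ldots,q$ execute a step with
\begin{align*}
O(V)&:=\big\{x\in L:\Pr[x_i(T)=x\mid V]\ge2^{-n/100}\big\}\;,\\
\sigma&:=\begin{cases}
x_i(T)&\text{if }x_i(T)\in\dom S\setminus(\dom V\cup O(V)),\\
\bot&\text{otherwise.}
\end{cases}
\end{align*}
\end{itemize}
The probability in $O(V)$ refers to the experiment so far. With
$O(V):=\emptyset$ for views that do not occur, this defines the learner.

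Within a round, let $U$ consist of the tree index of $T$ and an initial part
of its path. The part is empty when the round begins, and the $i$-th query
with its answer is added at the end of step $i$. The choice of $\sigma$
ensures that at all times
\begin{align}\label{eq:inv}
\dom U\cap\dom S\subseteq\dom V\;.
\end{align}
At the end of a round we have $U=T$.

Let $G_r$ be the decrease of $\df(V,S)$ caused by appending $T_r$. Let
$r^*\in\{0,\ldots,u\}$ be maximal such that $G_1,\ldots,G_{r^*}>n/100$. Note
that $G_r$ and $r^*$ are not random. Let $\alpha_s$ be the probability of an
announcement in step $s$, and let $\kappa$ be the sum of the $\alpha_s$ over
the first $r^*$ rounds.

\paragraph*{There are few announcements}
Consider the message $\sigma$ of step $s$. Given $V$, each position is
announced with probability less than $2^{-n/100}$. Therefore
\begin{align}\label{eq:surprise}
H(\sigma\mid V)\ge\alpha_sn/100\;.
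\end{align}
The indicator of $\sigma\ne\bot$ has entropy at most
$\alpha_s\tau+\frac1{uq}$, by comparison with a coin of bias
$\frac1{2uq}$. An announced position is determined by $U$, and it is one of
at most $uq$ positions of $S$. Hence
\begin{align}\label{eq:cheap}
H(\sigma\mid V,U),\;H(\sigma\mid V,S)\le
\lambda_s:=2\alpha_s\tau+\frac1{uq}\;.
\end{align}
The sum $\Lambda$ of the $\lambda_s$ over the first $r^*$ rounds is at most
$2\kappa\tau+1$. The initial deficiency is at most $M$. So (D1) and (D2)
show that for $1\le r\le r^*$, just after $T_r$ is appended,
\begin{align}\label{eq:budget}
0\le\df(V,S)\le M+\Lambda-(G_1+\dots+G_r)\;.
\end{align}

We bound $\kappa$ using the nonnegative potential
\begin{align*}
\Pi:=I(S;U\mid V)+2\df(V,S,U)+\tfrac89\df(V)\;.
\end{align*}

\begin{claim}\label{cl:potential}
Step $s$ increases $\Pi$ by at most $2\lambda_s-\frac19H(\sigma\mid V)$.
\end{claim}

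\begin{proof}
We treat the three parts of the step in order.

\emph{The message.} The term $I(S;U\mid V)$ changes by
\begin{align*}
-H(\sigma\mid V)+H(\sigma\mid V,S)+H(\sigma\mid V,U)-H(\sigma\mid V,S,U)
\le2\lambda_s-H(\sigma\mid V)\;.
\end{align*}
Since $\sigma$ is a function of $(V,S,U)$, the second term of $\Pi$ does not
change. By (D1) the third term grows by at most $\frac89H(\sigma\mid V)$.

\emph{The queries.} We make them one at a time, padding with idle moves.
Fix the current value of $V$, let $x\notin\dom V$ be the next position, and
put $b:=f(x)$. All quantities in this paragraph are conditioned on that
value of $V$. Let $d:=n-H(b)$, and for $Z\in\{S,U,(S,U)\}$ let
\begin{align*}
e_Z:=\EE_z\big[\one[x\notin\dom z]\,(n-H(b\mid Z=z))\big]\;,
\end{align*}
so that $n-H(b\mid Z)=n\Pr[x\in\dom Z]+e_Z$. By \eqref{eq:inv}, the events
$x\in\dom S$ and $x\in\dom U$ are disjoint. Consequently, the mutual
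information changes by
\begin{align*}
-H(b)+H(b\mid S)+H(b\mid U)-H(b\mid S,U)=d-e_S-e_U+e_{S,U}\;.
\end{align*}
By (D2), the other two terms of $\Pi$ decrease by $2e_{S,U}$ and $\frac89d$.
The total change is $\frac19d-(e_S+e_U+e_{S,U})$. Apply
Lemma~\ref{lem:cover} to $E_1:=\{x\notin\dom S\}$ and
$E_2:=\{x\notin\dom U\}$. Conditioning reduces entropy, so
$\Delta(E_1)\le e_S$, $\Delta(E_2)\le e_U$ and $\Delta(E_3)\le e_{S,U}$.
Thus the change is at most zero, and it remains so after averaging over $V$.

\emph{The extension of $U$.} Let $E$ be the event
$x_i(T)\notin\dom V\cup\{\bot\}$, which is determined by $(V,U)$. Let
$b:=f(x_i(T))$ on $E$, and $b:=\bot$ otherwise. The mutual information grows
by
\begin{align*}
I(S;b\mid V,U)\le n\Pr[E]-H(b\mid V,S,U)\;.
\end{align*}
On $E$ the position $x_i(T)$ lies outside $\dom S$, by the choice of
$\sigma$, and outside $\dom U$. So by (D2) the right-hand side is exactly
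the decrease of $\df(V,S,U)$, and $\Pi$ does not grow.
\end{proof}

\begin{claim}\label{cl:few}
We have $\kappa\le k/2$ and $r^*<u$.
\end{claim}

\begin{proof}
Consider the start of a round $r\le r^*$, when $T_r$ has been appended and
$U$ has been reset to a tree index. Then $H(U)\le M$. By (D1) and
\eqref{eq:budget}, the first two terms of $\Pi$ add up to at most
$M+2(2M+\Lambda)$. The third term is at most $M$ initially and does not
change between rounds. Summing Claim~\ref{cl:potential} over the first $r^*$
rounds and using \eqref{eq:surprise}, we obtain
\begin{align*}
\frac{\kappa n}{900}\le M+u(5M+2\Lambda)+2\Lambda\le7uM+8u\tau\kappa\;.
\end{align*}
For small $c_0$, \eqref{eq:params} gives $8u\tau\le n/1800$, and then
\begin{align*}
\kappa\le\frac{12600\,uM}n\le\frac n{400\tau}\le\frac k2\;.
\end{align*}
In particular $\Lambda\le M$. If $r^*=u$, then $G_1+\dots+G_u>2M$, which
contradicts \eqref{eq:budget}.
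\end{proof}

\paragraph*{The view has a large expectation}
At any moment, let $\cC\subseteq\cA(f)$ be the set of runs that, in place of
$T$, would have produced the same messages so far (with the same $f$ and the
same samples). All of them fit $V$. By induction, $T$ is uniform on $\cC$
given $(f,V,S)$: samples and queries reveal nothing more about $T$, and a
message restricts it to a subset.

Now stop the experiment after $r^*$ rounds, and let $F$ be the event that
$V$ is short. By Claim~\ref{cl:few} and Markov's inequality,
$\Pr[F]\ge\frac12$. The same claim gives $G_{r^*+1}\le n/100$.

On $F$, the next sample has the same joint distribution with $(f,V,S)$ as
$T$ does. Moreover, $\dom T\cap\dom S\subseteq\dom V$ by \eqref{eq:inv}. So
by (D3), the contribution of a short view $v$ to $G_{r^*+1}$ is $\Pr[V=v]$
times
\begin{align*}
n\EE\big[|\dom T\setminus\dom v|\;\big|\;v\big]-H(T\mid S,v)
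+\EE\big[\log|\cC|\;\big|\;v\big]
\ge\EE\big[\log|\cC|\;\big|\;v\big]-\log\mu(v)\;.
\end{align*}
Here we used $H(T\mid S,v)\le H(T\mid v)$ and \eqref{eq:gibbs}. The other
views contribute zero. Put $X:=\log\mu(V)-\log|\cC|+n/25$. Then
$\EE[X\one_F]\ge-n/100+n/50=n/100$. Since $X\le2M$,
\begin{align}\label{eq:large}
\Pr\big[F\text{ and }\mu(V)\ge2^{-n/25}|\cC|\big]\ge\frac n{200M}\;.
\end{align}

\paragraph*{Many runs fit the view}
On $F$ the messages are described by a \emph{code}, that is, a set of at
most $k$ pairs, each consisting of a step and an index into the list of
positions of $S$. There are at most $(2uq)^{2k}\le2^{n/50}$ codes. For a
fixed code, the quantity
\begin{align*}
\frac{|\cA(f)|}{|\cC|}\cdot\one[\text{the messages so far agree with the code}]
\end{align*}
starts at $1$ and is a supermartingale. Indeed, given $(f,V,S)$ the code
allows at most one next message. If that message restricts $\cC$ to $\cC'$,
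it is sent with probability $|\cC'|/|\cC|$. Summing over the codes and using
Markov's inequality,
\begin{align}\label{eq:class}
\Pr\big[F\text{ and }|\cC|<2^{-n/25}|\cA(f)|\big]\le2^{-n/50}\;.
\end{align}
By \eqref{eq:large} and \eqref{eq:class}, the view $V$ is as required in
Lemma~\ref{lem:learner} with probability at least
$\frac n{200M}-2^{-n/50}\ge\frac1n$. As $f$ is uniform on $\cB$, the lemma
follows. \qed

\subsection{Connection to earlier arguments}

Querying the likely positions in order to catch the intersection of two
computations is the idea of Impagliazzo and Rudich \cite{IR89} and of Barak
and Mahmoody \cite{BM09}. They show that an unlearned intersection is
unlikely when the oracle is uniform. We condition on an event of probability
$2^{-M}$, so such intersections do occur, and Claim~\ref{cl:potential}
serves to count them. Deficiency as a measure of progress is familiar from
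lifting theorems, e.g., \cite{GLMWZ16}. The sampling of
$T_1,\ldots,T_u$, and the comparison with a conditional expectation, are
taken from \cite{HH15}.

\section{Replaceable Queries}\label{sec:rep}

\paragraph*{Overview and our result}
Fix a construction $g$ with input length $m$ that makes at most
$q\le2^{n/100}$ queries, w.l.o.g.\ all distinct. Let $h$ be a partial
function from $\{0,1\}^n$ to $Y$, let $L$ be the complement of its domain,
and let $f$ be a uniformly random extension of $h$. We identify $f$ with an
element of $Y^L$, and count only positions in $L$ as queries of $g$.

Informally, a challenge $y$ can be embedded in a query if the output of $g$
would still have a preimage with $y$ located at many other positions.

\begin{definition}
Let $W\subseteq\{0,1\}^m$. An input $w\in W$ is \emph{isolated} in $W$ if it
is the only preimage of $z:=g^f(w)$ in $W$. A query $x$ of an isolated $w$
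is \emph{$t$-replaceable} in $W$ if at least $t$ positions
$x'\in L\setminus\{x\}$ have a \emph{witness}. This is an input $w'\in W$
that, under the oracle $f[x'\to f(x)]$, has output $z$ and does not
query $x$.
\end{definition}

Let $W_0:=\{0,1\}^m$, and obtain $W_{\ell+1}$ by keeping each element of
$W_\ell$ independently with probability $\frac12$. The \emph{level} of $w$
is
\begin{align*}
\ell(w):=\big\lceil\log|\{w'\in\{0,1\}^m:g^f(w')=g^f(w)\}|\big\rceil\;.
\end{align*}
In the experiment $\Pd$ we choose $f$ and $w$ uniformly, and then choose the
sets $W_\ell$ conditioned on $w\in W_{\ell(w)}$. Let $K$ be the number of
queries of $w$ that are $2^{0.39n}$-replaceable in $W_{\ell(w)}$, with
$K:=0$ if $w$ is not isolated there.

\begin{theorem}\label{thm:few}
There is $h$ with $|\dom h|\le2^n/10$ such that, under $\Pd$, the input $w$
is isolated in $W_{\ell(w)}$ with probability at least $1/e$, and
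$\EE[K]\le880(m+n+1)/n$.
\end{theorem}

The reason is that, in the presence of replaceable queries, making $f$
constant on a small random set shrinks the image of $g^f$. We choose $h$ so
that not much more shrinking is possible.

\paragraph*{Proofs}
Let $\rep(W)$ be the number of pairs $(w,x)$ such that $w$ is isolated in
$W$ and its query $x$ is $2^{n/4}$-replaceable in $W$. Set
$\rho:=2^{-n/5}$.

\begin{lemma}\label{lem:russo}
Fix $h$ and $W$. Let $y\leftarrow Y$, and let $D$ contain each element of
$L$ independently with probability $\rho$. Then
\begin{align*}
\EE\big[|g^f(W)|\big]-\EE\big[|g^{f[D\to y]}(W)|\big]
\ge\rho\Big(\tfrac14\EE[\rep(W)]-5q^2\rho|W|\Big)\;.
\end{align*}
\end{lemma}

\begin{proof}
All preimages in this proof are in $W$. Let $D$ have density
$\theta\in[0,\rho]$ instead, and let $\Gamma(\theta):=\EE[|g^{f[D\to y]}(W)|]$.
Let $\need_x(f)$ be the number of $z\in g^f(W)$ all of whose preimages query
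$x$. Then $|g^f(W)|-\need_x(f)$ does not depend on $f(x)$. We differentiate
one coordinate at a time, as in the Margulis--Russo formula. With
$D_x:=D\setminus\{x\}$ this gives
\begin{align}\label{eq:derivative}
\Gamma'(\theta)=\sum_{x\in L}\EE\big[\need_x(f[D_x\to f(x)])\big]
-\sum_{x\in L}\EE\big[\need_x(f[D_x\to y])\big]\;.
\end{align}
We compare both sums with $\Sigma:=\sum_x\EE[\need_x(f)]$. Note that the
computation on an input meets $D$ under $f$ if and only if it does under
$f[D\to y]$, and that this has probability at most $q\rho$.

\emph{The second sum.} Call $z$ affected if it is the output, under $f$ or
under $f[D\to y]$, of an input in $W$ that meets $D$. In expectation, at most
$2q\rho|W|$ strings are affected. Suppose $z$ is not affected and is counted
in $\need_x(f)$. Under $f[D_x\to y]$ it keeps its preimages, and it gains
none that avoids $x$, so it is still counted. Each $z$ is counted for at
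most $q$ positions $x$. Hence the second sum is at least
$\Sigma-2q^2\rho|W|$.

\emph{The first sum.} Put $f_x:=f[D_x\to f(x)]$. We first bound the expected
number of pairs $(x,w)$ such that under $f_x$ the input $w$ queries both $x$
and an element of $D_x$. If $x$ comes first, then under $f$ the input $w$
queries $x$ and meets $D$. If an element of $D_x$ comes first, rename $f(x)$
to $y$: then under $f[D\to y]$ the input $w$ meets $D$ and queries $x$. Each
case contributes at most $q^2\rho|W|$.

For every other pair $(x,z)$ counted in the first sum, $z$ has a preimage
under $f$ that queries $x$. Given $f$, at most $q|W|$ pairs have this
property. If such a pair is not counted in $\need_x(f)$, then $z$ also has a
preimage that avoids $x$. The pair can be counted in $\need_x(f_x)$ only if
that preimage meets $D$. These pairs contribute at most $q^2\rho|W|$.

Finally, let $(w,x)$ be counted in $\rep(W)$. Then $z=g^f(w)$ is counted in
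$\need_x(f)$, and distinct pairs $(w,x)$ give distinct pairs $(x,z)$. Let
$\theta\ge\rho/2$. Except with probability $(1-\rho/2)^{2^{n/4}}$, the set
$D$ contains a position $x'$ that has a witness. Condition on the first such
$x'$ in a fixed order, and fix a witness. Its computation under
$f[x'\to f(x)]$ meets $D\setminus\{x'\}$ with probability at most $q\rho$.
If it does not, then the witness is a preimage of $z$ under $f_x$ that
avoids $x$. So with probability at least $\frac12$ the string $z$ is not
counted in $\need_x(f_x)$.

Altogether, \eqref{eq:derivative} yields
\begin{align*}
\Gamma'(\theta)\le5q^2\rho|W|
-\tfrac12\one[\theta\ge\rho/2]\,\EE[\rep(W)]\;.
\end{align*}
Integrating over $[0,\rho]$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Put $m':=m+n+1$ and
\begin{align*}
\Phi(h):=\sum_{\ell=0}^{m+n}2^{\ell-m}\EE\big[|g^f(W_\ell)|\big]\in[0,m']\;.
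\end{align*}
Choose $h$ to minimise $\Phi(h)+10m'2^{-n}|\dom h|$. Comparing with the
empty function shows that $|\dom h|\le2^n/10$. Now extend $h$ by the value
$y$ on $D$, where $y$ and $D$ are as in Lemma~\ref{lem:russo}. By
minimality, $\Phi$ decreases by at most $10m'\rho$ in expectation. Since
$5q^2\rho\le1$, the lemma gives
\begin{align}\label{eq:levels}
\sum_{\ell=0}^{m+n}2^{\ell-m}\EE[\rep(W_\ell)]\le44m'\;.
\end{align}

Given $f$ and $w$ with $\ell(w)=\ell$, the input $w$ is isolated in $W_\ell$
with probability at least $(1-2^{-\ell})^{2^\ell-1}\ge1/e$. It remains to
bound $\EE[K]$.

Let $x$ be $2^{0.39n}$-replaceable. As $w$ is isolated, a witness for $x'$
has to query $x'$, and so it does this under $f$ as well. One witness
therefore serves at most $q$ positions, and we can choose at least
$2^{0.38n}$ positions with distinct witnesses. Fix an integer
$0\le j\le n/10$ and condition further on $w\in W_{\ell(w)+j}$. This does
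not change the distribution of $(f,w,W_{\ell(w)})$. The witnesses belong to
$W_{\ell(w)+j}$ independently, each with probability at least $2^{-n/10}$.
So $x$ is $2^{n/4}$-replaceable in $W_{\ell(w)+j}$ with probability at least
$\frac12$. Writing $\rep_w(W)$ for the contribution of $w$ to $\rep(W)$, we
get
\begin{align*}
\EE_{\Pd}[K]\le2\EE\Big[\sum_{w\in\{0,1\}^m}
2^{\ell(w)+j-m}\rep_w(W_{\ell(w)+j})\Big]\;,
\end{align*}
where on the right the sets are not conditioned. Sum this over $j$. For each
$w$ the levels $\ell(w)+j$ are distinct, so \eqref{eq:levels} gives
$\frac n{10}\EE[K]\le88m'$.
\end{proof}

\section{Hardness Amplification}\label{sec:amp}

\paragraph*{Overview}
We now prove Theorem~\ref{thm:main}. As in \cite{HS12}, we build an inverter
for $g^f$ that withholds the answers which could help the reduction. In the
tradition of \cite{Sim98}, we then show that it is insensitive to changing
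$f$ at one random position. The difficulty is that the decision to withhold
an answer could itself reveal something about $f$. This is why the decision
is made by the tests of Theorem~\ref{thm:tail}, which read few positions.

Suppose that an amplifier violates the bound, for a small enough constant
$c$. It remains an amplifier when $\delta$ or $\epsilon$ is increased. Raising
$\delta$ to $1/n$, or $\epsilon$ to $2^{-\sqrt n}$, does not change the
minimum in the theorem. So we assume $\delta\ge1/n$ and
$\epsilon\ge2^{-\sqrt n}$. Put $M:=2m+4n$. Since
$m<cn^{3/2}/\sqrt{\log(qn)}$ and $q\le2^{cn}$, condition \eqref{eq:range}
holds.

\paragraph*{The inverter}
Fix $h$ from Theorem~\ref{thm:few}. Choose independently:
\begin{itemize}
\item the extension $f$ and the sets $W_\ell$, as in Section~\ref{sec:rep};
\item a uniformly random function $\pi$ from the possible outputs of $g$ to
$\{0,1\}^{m+2n}$;
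\item a set $\cH$ of \emph{hard values}, which contains each element of $Y$
outside the image of $h$ independently with probability $3\delta/2$.
\end{itemize}
For $0\le\ell\le m$, $a\in\{0,1\}^{m+2n}$ and $y\in Y$ we define two systems
of depth $q$, each with at most $2^M$ trees.
\begin{itemize}
\item $\mathcal S(\ell,a)$ has a tree for each $w\in W_\ell$. It computes
$z=g^f(w)$ and accepts if $\pi(z)=a$.
\item $\mathcal S(\ell,a,y)$ has a tree for each $(w,i)\in W_\ell\times[q]$.
It simulates $g$ on $w$, but answers the $i$-th query with $y$ without asking
$f$. It accepts if there is an $i$-th query and the output $z$ has
$\pi(z)=a$. The position of that query is the \emph{special position} of
the run. It is not in the domain of the run.
\end{itemize}
Fix the tests of Theorem~\ref{thm:tail} for all these systems. They depend
on the sets $W_\ell$ and on $\pi$, but not on $f$ or $\cH$.

Let $w\in W_\ell$, $z=g^f(w)$ and $a=\pi(z)$. The pair $(\ell,w)$ is
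\emph{admissible for $z$} if:
\begin{enumerate}
\item[(A1)] no test of $\mathcal S(\ell,a)$ flags the run of $w$;
\item[(A2)] whenever the $i$-th query $x$ of $w$ has $f(x)\in\cH$, no test
of $\mathcal S(\ell,a,f(x))$ flags the run of $(w,i)$ without querying $x$.
\end{enumerate}
The inverter $\Inv_f(z)$ returns $w$ from the lexicographically first pair
admissible for $z$. If there is none, it returns $0^m$.

The next two lemmas are proved in Sections~\ref{sec:success}
and~\ref{sec:useless}. Their probabilities include all the choices above.

\begin{lemma}\label{lem:success}
For $w\leftarrow\{0,1\}^m$, the inverter finds a preimage of $g^f(w)$ with
probability at least
$\frac16\exp\big(-8000\,\delta\,(m+2n)/n\big)-2^{-\Omega(n)}$.
\end{lemma}

\begin{lemma}\label{lem:useless}
For $x\leftarrow\{0,1\}^n$, the probability that $f(x)\in\cH$ and
$R^{f,\Inv_f}$ finds a preimage of $f(x)$ is $2^{-\Omega(n)}$.
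\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\delta m/n<c\log\frac1\epsilon$ and $2^{-\sqrt n}\le\epsilon\le c$.
For small $c$ the bound of Lemma~\ref{lem:success} is therefore at least
$\frac16e^{-8000}\sqrt\epsilon-2^{-\Omega(n)}\ge2\epsilon$. So with
probability at least $\epsilon$ over our choices, $\Inv_f$ inverts $g^f$ on
at least an $\epsilon$ fraction of the inputs.

The expected fraction of positions $x$ with $f(x)\in\cH$ is at least
$0.9^2\cdot\frac32\delta>1.2\delta$. By the Chernoff bound, applied first to
$\cH$ and then to $f$, this fraction is at least $1.1\delta$ except with
probability $2^{-\Omega(n)}$. By Markov's inequality, the probability in
Lemma~\ref{lem:useless}, given our choices, is less than $\delta/10$ except
with probability $2^{-\Omega(n)}$.

Since $\epsilon\ge2^{-\sqrt n}$, some choice has all three properties. For
this choice $\Inv_f$ inverts $g^f$ with probability at least $\epsilon$,
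while $R^{f,\Inv_f}$ fails with probability more than $\delta$. This
contradicts Definition~\ref{def:amp}.
\end{proof}

\subsection{The inverter succeeds}\label{sec:success}

In this section, replaceable means $2^{0.39n}$-replaceable. We first show
that the tests rarely object to a query that is not replaceable.

Call $w\in W_\ell$ \emph{unlucky} in $W_\ell$ if it is isolated in $W_\ell$
and one of the following holds, where $a=\pi(g^f(w))$:
\begin{enumerate}
\item[(i)] condition (A1) fails;
\item[(ii)] for some $i$, the $i$-th query $x$ of $w$ is not replaceable in
$W_\ell$, but a test of $\mathcal S(\ell,a,f(x))$ flags the run of $(w,i)$
without querying $x$.
\end{enumerate}

\begin{claim}\label{cl:unlucky}
Given the sets $W_0,\ldots,W_m$, the expected number of inputs unlucky in
$W_\ell$ is $O(q\,2^{-n/10}|W_\ell|)$.
\end{claim}

\begin{proof}
Write $W=W_\ell$, and consider (i). For a given $w$, the probability that a
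different string in $g^f(W)$ has the same value of $\pi$ as $g^f(w)$ is at
most $2^{-2n}$. If this does not happen and $w$ is isolated, then $p(f)=1$
in $\mathcal S(\ell,a)$. The polynomials of the systems $\mathcal S(\ell,a)$
sum to $|W|$ over all $a$. So by Theorem~\ref{thm:tail}(3), case (i)
contributes at most $(2^{-2n}+2^{-n/10})|W|$.

For (ii) we count pairs $(w,i)$. Choose $f^\circ\leftarrow Y^L$ and
$y\leftarrow Y$. If $w$ has an $i$-th query $x$ under $f^\circ$, put
$f_{w,i}:=f^\circ[x\to y]$. Otherwise put $f_{w,i}:=f^\circ$. Each $f_{w,i}$
is uniform, so by linearity of expectation we may examine each pair $(w,i)$
under its own oracle $f_{w,i}$. The run of $(w,i)$ is the same under
$f^\circ$ and $f_{w,i}$, and so is the behaviour of every test that does not
query $x$.

Let $\cM_z$ be the set of pairs $(w,i)$ such that, under $f_{w,i}$, the
input $w$ has an $i$-th query and output $z$. We have
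$\sum_z|\cM_z|\le q|W|$. For a given pair in $\cM_z$, the probability that
$\pi(z')=\pi(z)$ for some $z'\ne z$ with $\cM_{z'}\ne\emptyset$ is at most
$q2^{-2n}$. Otherwise $p(f^\circ)=|\cM_z|$ in $\mathcal S(\ell,\pi(z),y)$.
Apply Theorem~\ref{thm:tail}(3) for fixed $\pi$ and $y$, and sum over $a$.
It follows that the sets with $|\cM_z|\le2^{n/2}$ contribute at most
$(q2^{-2n}+2^{-n/10})\,q|W|$ in expectation.

Now let $|\cM_z|>2^{n/2}$, and let $\cM'$ consist of those $(w,i)\in\cM_z$
for which $w$ is isolated under $f_{w,i}$. The pairs in $\cM'$ have distinct
special positions. Indeed, two pairs with the same special position have the
same oracle, so they have the same $w$ by isolation, and then the same $i$.

We claim that the special position is non-replaceable for at most
$2^{0.4n}$ pairs in $\cM'$. This is clear if $|\cM'|\le2^{0.4n}$. Otherwise,
note that at most $2q$ positions are queried by more than half of the runs
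of $\cM'$. Take $(w,i)\in\cM'$ whose special position $x$ is not one of
them. At least $|\cM'|/2-1\ge2^{0.39n}$ other pairs $(w',i')\in\cM'$ do not
query $x$. If $x'$ is the special position of such a pair, then $w'$
outputs $z$ and avoids $x$ under $f^\circ[x'\to y]$, and hence also under
$f_{w,i}[x'\to y]$. So $x$ is replaceable. As $2q\le2^{0.4n}$, the claim
about $\cM'$ follows.

Since $2^{0.4n}\le2^{-n/10}|\cM_z|$, the large sets $\cM_z$ contribute at
most $2^{-n/10}q|W|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:success}]
Call $w$ \emph{good} if it belongs to $W_{\ell(w)}$, is isolated there, and
$(\ell(w),w)$ is admissible. Distinct good inputs have distinct outputs. The
output of a good $w$ is inverted, and it has more than $2^{\ell(w)-1}$
preimages. The success probability is therefore at least
\begin{align*}
\tfrac12\EE\Big[\sum_w2^{\ell(w)-m}\one[w\text{ is good}]\Big]
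=\tfrac12\Pr_{\Pd}[w\text{ is good}]\;,
\end{align*}
where $\Pd$ is extended by the choice of $\pi$ and $\cH$.

An isolated $w$ is good unless it is unlucky or one of its $K$ replaceable
queries has a hard answer. By Claim~\ref{cl:unlucky}, under $\Pd$ it is
unlucky with probability at most
\begin{align*}
\sum_{\ell=0}^m2^{\ell-m}\,O\big(q\,2^{-n/10}\EE[|W_\ell|]\big)
=2^{-\Omega(n)}\;.
\end{align*}
The set $\cH$ is independent of $f$, $w$ and the sets $W_\ell$. Given these,
no replaceable query has a hard answer with probability at least
$(1-\frac32\delta)^K\ge e^{-3\delta K}$. Apply Jensen's inequality
conditioned on isolation, which has probability at least $1/e$. This gives
\begin{align*}
\Pr_{\Pd}[w\text{ is good}]\ge
e^{-1}\exp\big(-3e\,\delta\EE[K]\big)-2^{-\Omega(n)}\;.
\end{align*}
The bound on $\EE[K]$ from Theorem~\ref{thm:few} finishes the proof.
\end{proof}

\subsection{The inverter does not help}\label{sec:useless}

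Fix the sets $W_\ell$, the function $\pi$ and the set $\cH$. Call
$f^\circ\in Y^L$ \emph{typical} if the conclusion of
Theorem~\ref{thm:tail}(2) holds for all of our systems. By the union bound,
a uniform $f^\circ$ fails to be typical with probability at most
$(m+1)2^{m+2n}(2^n+1)2^{-M}\le2^{1-n}$.

\begin{claim}\label{cl:stable}
Let $f^\circ$ be typical and $y\in\cH$. For every $z$, at most $2^{0.92n}$
positions $x\in L$ satisfy $\Inv_{f^\circ[x\to y]}(z)\ne\Inv_{f^\circ}(z)$.
\end{claim}

\begin{proof}
We may assume that $z$ is a possible output of $g$. Let $a=\pi(z)$. In each
system, call an accepting run in $f^\circ$ a \emph{survivor} if it is not
flagged by a test whose queries lie in the set $B(f^\circ)$ of that system.
Each system has at most $2^{4n/5}$ survivors. For every $\ell$ we exclude
the following positions:
\begin{itemize}
\item the sets $B(f^\circ)$ of $\mathcal S(\ell,a)$ and
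$\mathcal S(\ell,a,y)$;
\item the special positions of the survivors of $\mathcal S(\ell,a,y)$;
\item for each survivor of $\mathcal S(\ell,a)$, its own queries and all
positions read when (A1) and (A2) are checked for it under $f^\circ$.
\end{itemize}
By Theorem~\ref{thm:tail}(1), we exclude at most
$(m+1)\cdot6q\,2^{0.9n}\le2^{0.92n}$ positions. Let $x$ be any other
position, and put $f:=f^\circ[x\to y]$. We show that the same pairs
$(\ell,w)$ are admissible for $z$ under $f^\circ$ and under $f$. Note that
$w$ queries $x$ under both oracles or under neither.

Suppose that $w$ does not query $x$. Then its computation is the same under
both oracles, and we may assume that the output is $z$. If its run is a
survivor of $\mathcal S(\ell,a)$, then checking (A1) and (A2) does not read
$x$, so the verdict is the same. Otherwise the run is flagged by a test that
does not read $x$, and (A1) fails under both oracles.

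Suppose that $x$ is the $i$-th query of $w$. If $g^{f^\circ}(w)=z$, then the
run of $w$ is not a survivor, because $x$ was not excluded. So (A1) fails
under $f^\circ$. If $g^f(w)=z$, then $(w,i)$ has an accepting run of
$\mathcal S(\ell,a,y)$ in $f^\circ$ with special position $x$. This run is
not a survivor either, so it is flagged by a test that does not read $x$.
The same test flags it under $f$. Since $y\in\cH$, condition (A2) fails
under $f$. Thus $(\ell,w)$ is admissible for $z$ under neither oracle.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:useless}]
All preimages of hard values lie in $L$, so it suffices to consider
$x\leftarrow L$. Choose $f^\circ$, $x$ and $y\leftarrow Y$ uniformly and
independently, and put $f:=f^\circ[x\to y]$. Then $f$ and $x$ are uniform
and independent, and $y=f(x)$.

Fix a typical $f^\circ$, a value $y\in\cH$ and the coins of $R$. The
execution of $R^{f^\circ,\Inv_{f^\circ}}(y)$ does not depend on $x$. By
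Claim~\ref{cl:stable}, for all but $(Q+1)2^{0.92n}$ positions $x$ the
execution of $R^{f,\Inv_f}(y)$ is identical to it and does not output $x$.
Hence
\begin{align*}
\eta:=\Pr\big[y\in\cH\text{ and }R^{f,\Inv_f}(y)=x\big]
\le\frac{(Q+1)2^{0.92n}}{|L|}+2^{1-n}=2^{-\Omega(n)}\;.
\end{align*}

Let $E$ be the event that $y\in\cH$ and $R^{f,\Inv_f}$ finds some preimage
of $y$. Let $s:=|f^{-1}(y)\cap L|$, so that $\EE[s]\le2$. Given $f$, $y$ and
the coins, $x$ is uniform among these $s$ positions. Therefore
$\eta=\EE[\one_E/s]$, and the Cauchy--Schwarz inequality gives
$\Pr[E]^2\le\EE[s]\cdot\EE[\one_E/s]\le2\eta$.
\end{proof}

\subsection{Optimality}\label{sec:opt}

Yao's direct product \cite{Yao82} is a $(\delta,\epsilon)$-amplifier with
$q=O(\frac1\delta\log\frac1\epsilon)$, $m=qn$, and $Q$ polynomial in
$1/\delta$ and $1/\epsilon$. Together with Theorem~\ref{thm:main} this gives:

\begin{corollary}
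Let $\delta\le\frac12$, $\epsilon\le c$ and
$\frac1\delta\log\frac1\epsilon\le\sqrt{n/\log n}$. Among
$(\delta,\epsilon)$-amplifiers with polynomial $q$ and $Q\le2^{cn}$, the
optimal input length is $\Theta(\frac n\delta\log\frac1\epsilon)$.
\end{corollary}

For larger $\frac1\delta\log\frac1\epsilon$ we do not determine the optimal
length. Our bound stays at $n^{3/2}/\sqrt{\log n}$, because
Lemma~\ref{lem:learner} uses $O((M/n)^2)$ announcements and the tests have
to enumerate the steps in which they occur. In particular, once $1/\delta$
exceeds this value, the bound of \cite{BCKR21} is larger than ours for the
direct product constructions that it covers. Finally,
Definition~\ref{def:amp} gives the reduction no advice depending on $f$ or
$A$, and we make no claim about reductions that receive such advice.

\end{document}
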